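\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate}
\usepackage[paper=letterpaper,margin=1in]{geometry}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{paralist}
\usepackage[font=small]{caption}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\eps}{\varepsilon}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\nnR}{\mathbb{R}_{\geq 0}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\OPT}{\mathrm{OPT}}
\DeclareMathOperator{\Poly}{Poly}
\DontPrintSemicolon

\begin{document}

\title{Submodular Maximization over a $k$-System:\\ Greedy is Optimal, and Knapsacks are Almost Free}
\author{Claude}
\date{Autonomous unpublished manuscript}
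\maketitle

\begin{abstract}
We study the maximization of a non-negative submodular function over a $k$-system. For monotone objectives, the greedy algorithm has been known since 1978 to give a $(k+1)$-approximation. Recent papers beat this ratio by a constant factor in the special case of matroid $k$-intersection. We prove that for general $k$-systems no improvement at all is possible: for every $k \geq 2$ and $\eps > 0$, a $(k+1-\eps)$-approximation requires exponentially many independence queries.

We then show that nearly the same ratio is attainable in the two standard generalizations of the problem. For non-monotone objectives, we give a deterministic algorithm whose ratio is arbitrarily close to $k + 2 + 1/k$, improving over $k + O(\sqrt{k})$. For monotone objectives under any constant number $d$ of additional knapsack constraints, we obtain a ratio arbitrarily close to $k + 1 + k/(e^k - 1)$. This ratio does not depend on $d$, improves over $k + \frac{7}{4}d + 1$, and is optimal up to a term that is exponentially small in $k$. The two generalizations can also be combined. Our algorithms execute a greedy procedure many times, and between executions they learn a price and a sampling rate for every element.

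\medskip
\noindent\textbf{keywords:} submodular function, $k$-system, greedy, knapsack constraints, query complexity
\end{abstract}

\section{Introduction} \label{sec:introduction}

Fisher, Nemhauser and Wolsey~\cite{fisher1978} proved that the greedy algorithm is a $(k+1)$-approximation for maximizing a monotone submodular function over the intersection of $k$ matroids. Their argument needs just one property of the constraint: inside every subset of the ground set, the sizes of any two maximal feasible sets differ by a factor of at most $k$ (see~\cite{calinescu2011} for a proof in this generality). Constraints with this property are called \emph{$k$-systems}~\cite{jenkyns1976,korte1978}. They include matroid $k$-intersection, $k$-set packing, matroid $k$-parity and the $k$-extendible systems of Mestre~\cite{mestre2006}.

Whether the greedy algorithm can be beaten has recently been answered for the more structured of these families. Building on work of Singer and Thiery~\cite{singer2025} on linear objectives, Feldman and Ward~\cite{feldman2026} obtained a ratio of $0.819k + O(\sqrt{k})$ for matroid $k$-parity, and Singer and Thiery~\cite{singer2026} then reduced it to $k/2 + o(k)$. For linear objectives, Hajiaghayi and Mittal~\cite{hajiaghayi2026} showed that the optimal ratio for matroid $k$-intersection is $(1/4 + o(1))k$. For general $k$-systems the question has remained open. Badanidiyuru and Vondr\'ak~\cite{badanidiyuru2014} ruled out ratios below $k$, and Feldman, Harshaw and Karbasi~\cite{feldman2017,feldman2023} ruled out ratios below $(1 - e^{-1/k})^{-1} = k + \frac12 + O(1/k)$. The latter bound is tight for matroids, that is, for $k = 1$~\cite{calinescu2011}, so it was a natural candidate for the true answer.

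The known gaps are wider in two well-studied generalizations. The first allows a \emph{non-monotone} objective. Gupta, Roth, Schoenebeck and Talwar~\cite{gupta2010} obtained a ratio of roughly $3k$ for this problem, Mirzasoleiman, Badanidiyuru and Karbasi~\cite{mirzasoleiman2016} obtained roughly $2k$, and Feldman et al.~\cite{feldman2017,feldman2023} reached $k + O(\sqrt{k})$. The best ratio we are aware of is $(1 + \sqrt{k})^2$, by a randomized algorithm of Cui et al.~\cite{cui2021}. The second generalization adds $d$ \emph{knapsack constraints}. For monotone objectives, the ratio $k + 2d + 1$ of~\cite{badanidiyuru2014} was improved to $k + \frac74 d + 1$ by Li, Feldman, Kazemi and Karbasi~\cite{li2022}. For non-monotone objectives, the best known ratio is $k + 2d + O(\sqrt{k + d})$~\cite{feldman2023}. In all these guarantees, one more knapsack costs more than one more matroid. Table~\ref{tab:results} compares them with the results of this paper.

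\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{llll}
\hline
Objective & Knapsacks & Previous ratio & This paper \\
\hline
Monotone & none & $k + 1$ \cite{fisher1978} & $k+1$ is optimal \\
Non-monotone & none & $k + 2\sqrt{k} + 1$ \cite{cui2021} & $k + 2 + 1/k$ \\
Monotone & $d$ & $k + \frac74 d + 1$ \cite{li2022} & $k^* + 1$ \\
Non-monotone & $d$ & $k + 2d + O(\sqrt{k + d})$ \cite{feldman2023} & $k^* + 2 + 1/k^*$ \\
\hline
\multicolumn{2}{l}{Lower bound (all rows, $k \geq 2$)} & $k + \frac12 + O(1/k)$ \cite{feldman2017} & $k + 1$ \\
\hline
\end{tabular}
\caption{Approximation ratios for submodular maximization over a $k$-system, with factors of $1 + \eps$ omitted. Here $k^* = k + k/(e^k - 1)$. Our algorithms for knapsack constraints run in polynomial time when $d$ is a constant, whereas the previous ones do so for every $d$.} \label{tab:results}
\end{table}

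\subsection{Our Results} \label{ssc:our_results}

Our first result determines the approximability of the monotone problem for every $k \geq 2$.

\begin{restatable}{theorem}{thmHardness} \label{thm:hardness}
For every real $k \geq 2$ and every $\eps \in (0, 1)$, any (possibly randomized) algorithm that guarantees a $(k + 1 - \eps)$-approximation for maximizing a non-negative monotone submodular function over a $k$-system $(E, \cI)$ must make $2^{\Omega(\eps^2 |E| / k^2)}$ independence queries. This holds even when the objective is the rank function of a partition matroid known to the algorithm.
\end{restatable}

Like the lower bounds of~\cite{badanidiyuru2014,feldman2017}, ours hides a large feasible set in a symmetric constraint. The new feature is that the constraint is aligned with the objective. An element that duplicates the value of a selected element can be added for free, so the solution of the algorithm never has to block it. Each selected element therefore eliminates $k + 1$ hidden elements: it blocks $k$ of them, and makes one more worthless.

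Next, we consider non-monotone objectives. The greedy algorithm compares its output $A$ with $f(A \cup O)$, where $O$ is an optimal solution. This quantity is close to $f(O)$ in expectation if every element appears in $A$ with small probability. Previous algorithms, including the non-monotone algorithm of~\cite{feldman2026}, keep these probabilities small by \emph{deleting} elements, either at random or because they were used in another solution. Deleted elements of $O$ are lost, and balancing this loss against the gap between $f(A \cup O)$ and $f(O)$ produces the $\sqrt{k}$ term.

We delete nothing. Instead, we put a \emph{price} on every element that is selected too often, and run the greedy algorithm on $f$ minus the prices. The analysis then loses the price of the unselected elements of $O$, but gains $k$ times the price of $A$. If every element with a positive price is selected a $1/(k+1)$ fraction of the time, the gain covers the loss.

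\begin{restatable}{theorem}{thmNonMonotone} \label{thm:non-monotone}
For every $k \geq 1$ and $\eps > 0$, there is a deterministic algorithm that runs in $\Poly(|E|, \eps^{-1})$ time and guarantees an approximation ratio of $(1 + \eps)(k + 2 + 1/k)$ for maximizing a non-negative (not necessarily monotone) submodular function over a $k$-system $(E, \cI)$.
\end{restatable}

Finally, we consider knapsack constraints. After a standard enumeration step, all costs are small. A random sample of a fractional solution $x$ of the knapsacks then obeys all of them with high probability, so we could run the greedy algorithm inside the sample. There are two difficulties with this plan. The first is that the choice of $x$ must take the $k$-system into account, although we have no tractable relaxation for it. We let every execution report how much it would have gained from each element, and we learn $x$ from these reports using an online learning algorithm. The second difficulty is that sampling misses elements of $O$, which adds $1$ to the approximation ratio. We avoid most of this loss by giving each element many chances to be sampled, and lowering its priority after each failure. The outcome is that a $k$-system with knapsacks behaves like a $k^*$-system without them, where
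\[
	k^* \triangleq \frac{k}{1 - e^{-k}} = k + \frac{k}{e^k - 1} \enspace.
\]

\begin{restatable}{theorem}{thmKnapsack} \label{thm:knapsack}
For every $k \geq 1$, integer $d \geq 1$ and $\eps \in (0,1)$, there is a randomized algorithm that runs in $|E|^{O(d^2/\eps^4)}$ time and guarantees an approximation ratio of $(1 + \eps)(k^* + 1)$ for maximizing a non-negative monotone submodular function subject to a $k$-system $(E, \cI)$ and $d$ knapsack constraints. For non-negative submodular functions that are not necessarily monotone, the ratio is $(1 + \eps)(k^* + 2 + 1/k^*)$.
\end{restatable}

For example, $k^* + 1 < 4.16$ for $k = 3$ and $k^* + 1 < 6.04$ for $k = 5$, regardless of $d$. By Theorem~\ref{thm:hardness}, ratios below $4$ and $6$, respectively, are impossible even without knapsacks.

Our results leave some gaps. For non-monotone objectives, we only place the optimal ratio between $k + 1$ and $k + 2 + 1/k$. Theorem~\ref{thm:hardness} does not cover the range $1 < k < 2$ or the subclass of $k$-extendible systems. Also, for matroid $k$-intersection without knapsacks and with large $k$, the specialized algorithms cited above have better ratios than ours.

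\subsection{Additional Related Work} \label{ssc:related_work}

For $k$-extendible systems, the ratio $k + 2 + 1/k$ was obtained by the Sample Greedy algorithm of~\cite{feldman2017}, which keeps each element with probability $1/(k+1)$, and later by a deterministic algorithm~\cite{feldman2023}. Both analyses rely on an exchange property that general $k$-systems lack. We take the target frequency $1/(k+1)$ from these works.

For the intersection of $k$ matroids and a constant number of knapsacks, Chekuri, Vondr\'ak and Zenklusen~\cite{chekuri2014} obtained ratios that do not depend on $d$, namely $k/0.38$ for monotone objectives and $k/0.19$ for non-monotone ones. Theorem~\ref{thm:knapsack} reduces the coefficient of $k$ in both ratios to $1$. For $k$ matroids, a single knapsack and a monotone objective, Sarpatwar, Schieber and Shachnai~\cite{sarpatwar2019} obtained the ratio $(k+1)/(1 - e^{-(k+1)})$, which is slightly better than ours in that special case.

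Several of our tools are borrowed. The price update is the projected subgradient step for Lagrange multipliers, and we analyze it with the usual quadratic potential (see, e.g.,~\cite{neely2010}). The enumeration step follows~\cite{kulik2013,chekuri2014}. The exponential rule for lowering priorities comes from online bipartite matching~\cite{karp1990,aggarwal2011}, and the way we split the gain of a selected element into two parts follows the analysis of Devanur, Jain and Kleinberg~\cite{devanur2013} for that problem.

\paragraph{Paper Structure.} Section~\ref{sec:preliminaries} contains definitions and known facts. Sections~\ref{sec:hardness} and~\ref{sec:non-monotone} prove Theorems~\ref{thm:hardness} and~\ref{thm:non-monotone}, respectively. Section~\ref{sec:knapsack} presents the algorithm for knapsack constraints, and Section~\ref{sec:analysis} analyzes it and proves Theorem~\ref{thm:knapsack}.

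\section{Preliminaries} \label{sec:preliminaries}

Throughout the paper, $E$ is a ground set of size $n$. We write $S + e$ for $S \cup \{e\}$, and $y(S)$ for $\sum_{e \in S} y_e$ when $y$ is a vector. The indicator of a condition is denoted by $\one[\cdot]$.

\subsection{Constraint Preliminaries}

\paragraph{$k$-Systems.} An \emph{independence system} is a pair $(E, \cI)$ in which $\cI \subseteq 2^E$ is non-empty and closed under taking subsets. The sets of $\cI$ are called \emph{independent}, and an inclusion-wise maximal independent subset of $Y \subseteq E$ is a \emph{base} of $Y$. For a real number $k \geq 1$, the pair is a \emph{$k$-system} if $|T| \leq k|S|$ for every $Y \subseteq E$, every base $S$ of $Y$ and every independent set $T \subseteq Y$. Algorithms receive $k$, and access $\cI$ through an oracle that tells whether a given set is independent. Every independence system is an $n$-system and our ratios increase with $k$, so our algorithms may assume that $k \leq n$. By increasing $k$ slightly, they may also assume that it is rational.

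Our algorithms use the definition of a $k$-system only through the following form of the classical charging argument~\cite{jenkyns1976,korte1978,fisher1978}.

\begin{lemma} \label{lem:charging}
Let $\{a_1, \dotsc, a_s\}$ and $O$ be independent sets of a $k$-system, and let $\theta_1 \geq \dotsb \geq \theta_s \geq 0$. For $o \in O$, let $i(o)$ be the smallest $i$ such that $\{a_1, \dotsc, a_i\} + o \notin \cI$, and let $\theta(o) \triangleq \theta_{i(o)}$. If there is no such $i$, let $i(o) \triangleq \infty$ and $\theta(o) \triangleq 0$. Then, $\sum_{o \in O} \theta(o) \leq k \sum_{i = 1}^s \theta_i$.
\end{lemma}
\begin{proof}
Let $O_i \triangleq \{o \in O \mid i(o) \leq i\}$. The set $\{a_1, \dotsc, a_i\}$ is a base of $\{a_1, \dotsc, a_i\} \cup O_i$, and $O_i$ is independent. Hence, $|O_i| \leq ki$. Setting $\theta_{s + 1} = 0$, we get
\[
	\sum_{o \in O} \theta(o) = \sum_{i = 1}^s (\theta_i - \theta_{i + 1}) |O_i| \leq k \sum_{i = 1}^s (\theta_i - \theta_{i + 1}) \cdot i = k \sum_{i = 1}^s \theta_i \enspace. \qedhere
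\]
\end{proof}

\paragraph{Knapsacks.} Knapsack constraints are given by cost vectors $c_1, \dotsc, c_d \in \nnR^E$. A set $S$ is \emph{feasible} if $S \in \cI$ and $c_i(S) \leq 1$ for every $i \in [d]$. Without knapsacks, feasible simply means independent. We assume that every singleton is feasible, since all other elements can be discarded.

\subsection{Objective Function Preliminaries}

For a set function $f\colon 2^E \to \mathbb{R}$, let $f(T \mid S) \triangleq f(S \cup T) - f(S)$ and $f(e \mid S) \triangleq f(\{e\} \mid S)$. The function is \emph{submodular} if $f(e \mid S) \geq f(e \mid T)$ whenever $S \subseteq T$ and $e \notin T$, and \emph{monotone} if all these marginals are non-negative. Submodularity implies $f(T \mid S) \leq \sum_{e \in T \setminus S} f(e \mid S)$, and it is preserved when a linear function is subtracted from $f$.

The objective is accessed through a value oracle, and $\OPT$ denotes its maximum value over the feasible sets. An algorithm has approximation ratio $\rho$ if it always returns a feasible set, and the expected value of this set is at least $\OPT/\rho$. We need the following lemma of Buchbinder et al.~\cite{buchbinder2014}.

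\begin{lemma} \label{lem:sampling}
Let $f\colon 2^E \to \nnR$ be submodular, and let $A$ be a random set that contains each element with probability at most $p$, with arbitrary correlations. Then, $\bE[f(O \cup A)] \geq (1 - p) f(O)$ for every set $O \subseteq E$.
\end{lemma}
\begin{proof}
Order the elements as $e_1, \dotsc, e_n$ so that the probabilities $p_i \triangleq \Pr[e_i \in A]$ are non-increasing. Let $p_{n+1} \triangleq 0$ and $O_i \triangleq O \cup \{e_1, \dotsc, e_i\}$. By submodularity and non-negativity,
\[
	\bE[f(O \cup A)] \geq f(O) + \sum_{i=1}^n p_i f(e_i \mid O_{i-1}) = (1 - p_1) f(O) + \sum_{i=1}^n (p_i - p_{i+1}) f(O_i) \geq (1 - p) f(O) \enspace. \qedhere
\]
\end{proof}

\section{Optimality of the Greedy Algorithm} \label{sec:hardness}

In this section, we prove Theorem~\ref{thm:hardness}. Fix $k \geq 2$ and $\eps \in (0,1)$, let $m$ be a large integer, and define
\[
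	L \triangleq \lceil \eps m / 2 \rceil \enspace, \qquad r \triangleq \lfloor (k + 1) m \rfloor - L \enspace, \qquad N \triangleq \lceil 24 (k + 1) / \eps \rceil \enspace.
\]
The ground set is the disjoint union of $r$ \emph{classes} with $N$ elements each. The objective $f(S)$ is the number of classes that $S$ meets. We call a set \emph{thin} if it contains at most two elements of each class. The algorithm will be unable to distinguish the real constraint from
\[
	\cV \triangleq \{S \subseteq E \mid S \text{ is thin and } f(S) \leq m\} \enspace.
\]

The real constraint depends on a hidden set $O$ that contains one element of each class. We call the elements of $E \setminus O$ \emph{decoys}, and let $j(S) \triangleq f(S \setminus O)$ be the number of classes in which $S$ has a decoy. Define
\[
	b(j) \triangleq \max\Big\{m, \Big\lceil \frac{r - j}{k} \Big\rceil\Big\} \enspace, \qquad
	\cJ_O \triangleq \{S \subseteq E \mid S \text{ is thin and } f(S) \leq b(j(S))\} \enspace,
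\]
and let $\cI_O \triangleq \cJ_O \cup 2^O$. The functions $f$ and $j$ are monotone and $b$ is non-increasing, so $\cI_O$ is closed under taking subsets. Moreover, $\cV \subseteq \cI_O$, every set of $\cI_O$ is thin, and the optimal value is $f(O) = r$.

\begin{observation} \label{obs:hard_basic}
The above families obey the following.
\begin{compactenum}
	\item Every set $S \in \cI_O \setminus \cV$ contains at least $L$ elements of $O$. \label{item:hidden}
	\item Every set $S \in \cJ_O$ has size at most $2m$. \label{item:size}
\end{compactenum}
\end{observation}
\begin{proof}
Note that $(r - j)/k \leq m + (m - L - j)/k$. Thus, $b(j) = m$ when $j \geq m - L$, and $b(j) \leq m + (m - L - j)$ when $j < m - L$.

For claim~\ref{item:hidden}, a set $S \in \cI_O \setminus \cV$ has $f(S) > m$. If $S \subseteq O$, we are done because $m \geq L$. Otherwise $S \in \cJ_O$, so $b(j(S)) > m$ and $j(S) < m - L$. Hence, $|S \cap O| \geq f(S) - j(S) > L$.

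For claim~\ref{item:size}, if $S$ has two elements in a class, then one of them is a decoy. Thus, $|S| \leq f(S) + j(S)$. If $j(S) \geq m - L$, this is at most $2f(S) \leq 2m$. Otherwise, it is at most $b(j(S)) + j(S) \leq 2m - L$.
\end{proof}

\begin{lemma} \label{lem:k_system}
For every choice of $O$, the pair $(E, \cI_O)$ is a $k$-system.
\end{lemma}
\begin{proof}
Let $S$ be a base of a set $Y$, and let $T \subseteq Y$ be independent. If $S$ meets every class that $T$ meets, then $|T| \leq 2f(T) \leq 2f(S) \leq k|S|$. Otherwise, let $e \in T$ belong to a class that $S$ does not meet. The set $S + e$ is thin but not independent, so $f(S) + 1 > b(j(S + e))$. Both sides are integers, and therefore
\begin{equation} \label{eq:stuck}
	f(S) \geq b(j(S + e)) \geq m \enspace.
\end{equation}
If $T \in \cJ_O$, then Observation~\ref{obs:hard_basic} gives $|T| \leq 2m \leq k|S|$.

It remains to consider $T \subseteq O$. In this case $j(S + e) = j(S)$, so~\eqref{eq:stuck} gives $r - j(S) \leq k f(S)$. Since $T$ has at most one element in each class, at most $k f(S)$ of its elements lie in classes in which $S$ has no decoy. Now consider $o \in T$ whose class contains a decoy of $S$. In particular, $S \not\subseteq O$, and so $S \in \cJ_O$. If this decoy were the only element of $S$ in the class, then $S + o$ would be thin and would have the same values of $f$ and $j$ as $S$. It would then be independent, contradicting the maximality of $S$. Thus, $S$ has two elements in the class of $o$. There are $|S| - f(S)$ classes in which $S$ has two elements, and hence
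\[
	|T| \leq k f(S) + (|S| - f(S)) \leq k|S| \enspace. \qedhere
\]
\end{proof}

\thmHardness*
\begin{proof}
Choose the element of $O$ in each class uniformly and independently. A fixed set that is not thin belongs to neither $\cI_O$ nor $\cV$. A fixed thin set $S$ contains the hidden element of each class with probability at most $2/N$, independently across classes. By Observation~\ref{obs:hard_basic}, every fixed set $S$ therefore obeys
\[
	\Pr[S \in \cI_O \setminus \cV] \leq \binom{r}{L} \Big(\frac{2}{N}\Big)^L \leq \Big(\frac{2er}{LN}\Big)^L \leq \Big(\frac{e}{6}\Big)^L \leq 2^{-L} \enspace.
\]

Consider an algorithm that makes at most $2^{L/2} - 1$ queries. Fix its random bits, and answer its queries according to $\cV$. Its queries and its output then form a list of at most $2^{L/2}$ sets that does not depend on $O$. With probability at least $1 - 2^{-L/2}$, none of these sets is in $\cI_O \setminus \cV$. In this event, the algorithm behaves in the same way on the constraint $\cI_O$. Its output belongs to $\cI_O$, and hence also to $\cV$, so its value is at most $m$.

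Averaging over the random bits, there is a choice of $O$ for which the expected value of the output is at most $m + r 2^{-L/2}$. By Lemma~\ref{lem:k_system}, this choice gives a valid instance, and its optimal value is $r$. The ratio $r / (m + r2^{-L/2})$ tends to $k + 1 - \eps/2$ as $m$ grows, so it exceeds $k + 1 - \eps$ for large $m$. Finally, $|E| = rN = O(k^2 m / \eps)$, and thus $L = \Omega(\eps^2 |E| / k^2)$.
\end{proof}

\section{Algorithm for Non-monotone Submodular Functions} \label{sec:non-monotone}

This section proves Theorem~\ref{thm:non-monotone}. We present the pricing method as a framework, Algorithm~\ref{alg:prices}, because Section~\ref{sec:knapsack} uses it again with a different subroutine. The framework receives a non-negative submodular function $h$ on at most $n$ elements, a number $W > 0$ that upper bounds $h(e \mid \emptyset)$ for every element $e$, parameters $\kappa \geq 1$ and $\eps \in (0, 1/10]$, and an integer $T \geq (\kappa + 1) n / \eps^2$. One should think of $\kappa$ as the parameter $k$ of the constraint.

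\begin{algorithm}
\caption{\textsc{Priced Repetitions} $(h, W, \kappa, \eps, T)$} \label{alg:prices}
Let $p \gets \frac{1}{\kappa + 1}$, $\eta \gets \frac{2 \eps W}{(\kappa + 1) n}$, and $\pi^1_e \gets 0$ for every element $e$.\;
\For{$t = 1$ \KwTo $T$}{
	Define $g^t(S) \triangleq h(S) - \pi^t(S)$.\;
	Execute the subroutine on $g^t$, and let $A^t$ be its output.\;
	Let $\pi^{t+1}_e \gets \max\{0, \pi^t_e + \eta(\one[e \in A^t] - p)\}$ for every element $e$. \label{line:price}\;
}
\Return the set $A^t$ with the largest value $h(A^t)$.
\end{algorithm}

For now, we require only that the subroutine outputs sets in which every element $e$ has $g^t(e \mid \emptyset) > 0$. By submodularity, this is true of any subroutine that adds only elements with a positive marginal. The next lemma and proposition hold for every execution, even if the subroutine is randomized and depends on earlier iterations. The lemma says that no element is selected much more than a $p$ fraction of the time, and that an element is selected about this often while its price is high.

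\begin{lemma} \label{lem:prices}
For every element $e$,
\[
	\frac{1}{T} \sum_{t=1}^T \one[e \in A^t] \leq p + \eps
	\qquad \text{and} \qquad
	\frac{1}{T} \sum_{t=1}^T \pi^t_e \cdot (\one[e \in A^t] - p) \geq -\frac{\eta}{2} \enspace.
\]
\end{lemma}
\begin{proof}
The price of $e$ increases only when $e \in A^t$, which requires $\pi^t_e < W$, and it increases by at most $\eta$. Thus, $\pi^{T+1}_e \leq W + \eta \leq 2W$. Summing the inequality $\pi^{t+1}_e \geq \pi^t_e + \eta(\one[e \in A^t] - p)$ over $t$ gives
\[
	\sum_{t=1}^T (\one[e \in A^t] - p) \leq \frac{2W}{\eta} = \frac{(\kappa + 1) n}{\eps} \leq \eps T \enspace,
\]
which is the first claim. The second follows by summing $(\pi^{t+1}_e)^2 \leq (\pi^t_e)^2 + 2 \eta \pi^t_e (\one[e \in A^t] - p) + \eta^2$ over $t$ and using $\pi^1_e = 0$.
\end{proof}

\begin{proposition} \label{prop:prices}
Fix any set $O$, and let $\Delta^t \triangleq g^t(O \mid A^t) - \kappa \cdot g^t(A^t)$. Then,
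\[
	\frac{\kappa + 1}{T} \sum_{t=1}^T h(A^t) \geq \Big(\frac{\kappa}{\kappa + 1} - \eps\Big) h(O) - \eps W - \frac{1}{T} \sum_{t=1}^T \Delta^t \enspace.
\]
\end{proposition}
\begin{proof}
Substituting the definition of $g^t$ into that of $\Delta^t$ and rearranging yields
\begin{equation} \label{eq:identity}
	(\kappa + 1) h(A^t) = h(O \cup A^t) + \big[\kappa \cdot \pi^t(A^t) - \pi^t(O \setminus A^t)\big] - \Delta^t \enspace.
\end{equation}
We average this equality over $t$. For a uniformly random $t \in [T]$, the set $A^t$ contains each element with probability at most $p + \eps$ by Lemma~\ref{lem:prices}. Lemma~\ref{lem:sampling} then shows that the average of $h(O \cup A^t)$ is at least $(1 - p - \eps) h(O)$. Since prices are non-negative, the expression in brackets is at least
\[
	\kappa \cdot \pi^t(O \cap A^t) - \pi^t(O \setminus A^t) = (\kappa + 1) \sum_{o \in O} \pi^t_o \cdot (\one[o \in A^t] - p) \enspace.
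\]
By Lemma~\ref{lem:prices}, its average is at least $-(\kappa + 1) n \eta / 2 = -\eps W$.
\end{proof}

The terms $\Delta^t$ are never positive when the subroutine is the greedy algorithm, and this gives our second theorem.

\thmNonMonotone*
\begin{proof}
We may assume $\eps \leq 1/10$. Let $W \triangleq \max_{e \in E} f(\{e\}) \leq \OPT$. If $W = 0$, then no marginal is positive and the empty set is optimal. Otherwise, execute Algorithm~\ref{alg:prices} with $h = f$, $\kappa = k$ and $T = \lceil (k+1) n / \eps^2 \rceil$. Given a function $g$, the subroutine starts with $A = \emptyset$. As long as there is an element $e$ with $A + e \in \cI$ and $g(e \mid A) > 0$, it adds such an element with the largest marginal.

Let $O$ be an optimal solution, and consider one execution of the subroutine. Let $a_1, \dotsc, a_s$ be the elements of its output $A$ in their order of addition, and let $\theta_i \triangleq g(a_i \mid \{a_1, \dotsc, a_{i-1}\})$. These values are positive and non-increasing, so Lemma~\ref{lem:charging} applies. We claim that $g(o \mid A) \leq \theta(o)$ for every $o \in O \setminus A$. If $A + o \in \cI$, then $g(o \mid A) \leq 0$ because the subroutine stopped. Otherwise, adding $o$ was still allowed by the constraint when $a_{i(o)}$ was chosen, and so $g(o \mid A) \leq g(o \mid \{a_1, \dotsc, a_{i(o) - 1}\}) \leq \theta(o)$. Therefore,
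\[
	g(O \mid A) \leq \sum_{o \in O} \theta(o) \leq k \cdot (g(A) - g(\emptyset)) \leq k \cdot g(A) \enspace.
\]
Hence $\Delta^t \leq 0$ for every $t$. By Proposition~\ref{prop:prices}, the output $A^*$ of Algorithm~\ref{alg:prices} obeys
\[
	(k + 1) f(A^*) \geq \Big(\frac{k}{k+1} - 2\eps\Big) \OPT \geq (1 - 4\eps) \cdot \frac{k}{k+1} \cdot \OPT \enspace.
\]
Since $(k+1)^2/k = k + 2 + 1/k$, the ratio follows by rescaling $\eps$. The algorithm consists of $O(kn/\eps^2) = O(n^2/\eps^2)$ executions of the greedy algorithm.
\end{proof}

\section{Algorithm for Knapsack Constraints} \label{sec:knapsack}

In this section, we describe the algorithm of Theorem~\ref{thm:knapsack}. Fix $\eps \in (0, 1/10]$, and let
\[
	\delta \triangleq \eps^3 / d \enspace, \qquad q \triangleq \lceil d^2 / \eps^4 \rceil \enspace, \qquad M \triangleq \lceil k^2 / \eps \rceil \enspace.
\]
The algorithm enumerates a set $G$ of $q$ elements, and keeps only elements whose costs are at most a $\delta$ fraction of the remaining budgets. Each such element gets up to $M$ chances to be sampled. On its $j$-th chance, its priority is its marginal multiplied by
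\[
	\psi_j \triangleq 1 - (1 + k/M)^{j - M - 1} \enspace.
\]
Note that $1 > \psi_1 > \dotsb > \psi_{M+1} = 0$. Finally, let $\kappa \triangleq (1 + 4\eps) k / \psi_1$ and $T \triangleq \lceil (\kappa + 1) n^2 / \eps^2 \rceil$.

\begin{observation} \label{obs:psi}
For every $j \in [M + 1]$, it holds that $\psi_j + \frac{k}{M} \sum_{i = 1}^{j - 1} (1 - \psi_i) = \psi_1$. Moreover, $\psi_1 \geq (1 - \eps)(1 - e^{-k})$, and thus $k \leq \kappa \leq \frac{1 + 4\eps}{1 - \eps} \cdot k^*$.
\end{observation}
\begin{proof}
The first claim follows by summing the equality $\psi_i - \psi_{i+1} = \frac{k}{M}(1 - \psi_i)$. For the second, the inequality $\ln(1 + z) \geq z - z^2/2$ gives $1 - \psi_1 \leq e^{-k + k^2/(2M)} \leq (1 + \eps) e^{-k}$. It remains to note that $e^{-k} \leq 1 - e^{-k}$ for $k \geq 1$.
\end{proof}

Given a feasible set $G$ with $|G| = q$ and $f(G) > 0$, we define a \emph{residual instance}. Let $W \triangleq f(G)/q$ and $b_i \triangleq 1 - c_i(G)$. The residual ground set, objective and knapsack polytope are
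\begin{gather*}
	E_G \triangleq \{e \in E \setminus G \mid f(e \mid G) \leq W \text{ and } c_i(\{e\}) \leq \delta b_i \text{ for all } i \in [d]\} \enspace, \\
	h(S) \triangleq f(G \cup S) \enspace, \qquad
	P \triangleq \{x \in [0,1]^{E_G} \mid c_i \cdot x \leq b_i \text{ for all } i \in [d]\} \enspace.
\end{gather*}
The function $h$ is non-negative and submodular on $E_G$, and its marginals are at most $W$.

Algorithm~\ref{alg:sampled} is our subroutine for the residual instance. It receives a function $g = h - \pi$ with non-negative prices $\pi$, and a vector $x \in P$ of sampling rates. We call each iteration of its loop a \emph{test}. Besides a set $A$, it returns a vector $v$ that records how valuable the tests of each element were, whether or not they succeeded. Notice that $G \cup A$ is always feasible.

\begin{algorithm}
\caption{\textsc{Discounted Sampling Greedy} $(g, x)$} \label{alg:sampled}
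For every $e \in E_G$ and $j \in [M]$, independently draw $X_{e,j} \in \{0, 1\}$ with mean $(1 - \eps) x_e / M$.\;
Let $A \gets \emptyset$, and let $j_e \gets 1$ and $v_e \gets 0$ for every $e \in E_G$.\;
\While{some $e \in E_G \setminus A$ has $j_e \leq M$, $(G \cup A) + e \in \cI$ and $g(e \mid A) > 0$ \label{line:candidate}}{
	Let $e$ be such an element with the largest priority $\psi_{j_e} \cdot g(e \mid A)$.\;
	Update $v_e \gets v_e + \frac{k}{M} (1 - \psi_{j_e}) \cdot g(e \mid A)$. \label{line:report}\;
	\If{$X_{e, j_e} = 1$}{
		\lIf{$c_i(A + e) > b_i$ for some $i \in [d]$}{abort the loop.}
		Update $A \gets A + e$.\;
	}
	Update $j_e \gets j_e + 1$.\;
}
\Return $A$ and $v$.
\end{algorithm}

The complete algorithm appears as Algorithm~\ref{alg:knapsack}. It chooses the sampling rates by projecting the scaled sum of all previous vectors $v$ onto $P$.

\begin{algorithm}
\caption{\textsc{Knapsack Algorithm} $(E, f, \cI, c_1, \dotsc, c_d, \eps)$} \label{alg:knapsack}
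\ForEach{feasible set $G$ with $|G| \leq q$}{
	Record $G$ as a solution.\;
	\If{$|G| = q$ and $f(G) > 0$}{
		Construct the residual instance of $G$, and let $\lambda \gets \eps / (2nkW)$.\;
		Execute Algorithm~\ref{alg:prices} on $(h, W, \kappa, \eps, T)$ with the following subroutine. In iteration $t$, let $x^t$ be the Euclidean projection of $\lambda \sum_{s < t} v^s$ onto $P$, and let $(A^t, v^t)$ be the output of Algorithm~\ref{alg:sampled} on $(g^t, x^t)$. In the monotone version of the problem, skip Line~\ref{line:price} of Algorithm~\ref{alg:prices}, so that all prices remain zero.\;
		Record the union of $G$ and the output of Algorithm~\ref{alg:prices} as a solution.\;
	}
}
\Return the recorded solution with the largest value.
\end{algorithm}

Each execution of Algorithm~\ref{alg:sampled} makes at most $nM$ tests, and $M$ and $T$ are polynomial in $n$ and $\eps^{-1}$. Each projection is a convex quadratic program with data of polynomial size, so it can be computed in polynomial time~\cite{kozlov1980}. The running time of Algorithm~\ref{alg:knapsack} is therefore $n^{O(q)} = n^{O(d^2/\eps^4)}$.

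\section{Analysis of the Algorithm for Knapsack Constraints} \label{sec:analysis}

The analysis has three steps. Section~\ref{ssc:guess} identifies a good set $G$. Section~\ref{ssc:single} analyzes one execution of Algorithm~\ref{alg:sampled}, and obtains the guarantee of the greedy algorithm up to an error term that is linear in $v$. Section~\ref{ssc:learning} shows that the choice of the vectors $x^t$ makes this error small on average.

\subsection{Choosing the Enumerated Set} \label{ssc:guess}

Let $O^*$ be an optimal solution. If $|O^*| \leq q$, then Algorithm~\ref{alg:knapsack} records it, so assume $|O^*| > q$. Order $O^*$ so that each element has the largest marginal, among the remaining elements of $O^*$, with respect to its predecessors. Let $G$ consist of the first $q$ elements. For $o \in O^* \setminus G$, submodularity implies that $f(o \mid G)$ is at most each of the first $q$ marginals in this order. Hence,
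\begin{equation} \label{eq:small_marginals}
	f(o \mid G) \leq \frac{f(G) - f(\emptyset)}{q} \leq \frac{f(G)}{q} \enspace.
\end{equation}
If $f(G) = 0$, this implies $\OPT = 0$, and there is nothing to prove. From now on we assume $f(G) > 0$, consider only the residual instance of this set $G$, and let $O \triangleq O^* \cap E_G$.

\begin{lemma} \label{lem:guess}
The set $G \cup O$ is feasible, the indicator vector of $O$ belongs to $P$, and $h(O) \geq (1 - \eps) \OPT$.
\end{lemma}
\begin{proof}
The first two claims hold because $G \cup O \subseteq O^*$. By~\eqref{eq:small_marginals}, every element $o \in O^* \setminus (G \cup O)$ has $c_i(\{o\}) > \delta b_i$ for some $i$. Since $c_i(O^* \setminus G) \leq b_i$, there are at most $d / \delta$ such elements. Using submodularity and~\eqref{eq:small_marginals} again,
\[
	\OPT - h(O) \leq \frac{d}{\delta} \cdot \frac{f(G)}{q} \leq \eps f(G) \leq \eps \cdot \OPT \enspace. \qedhere
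\]
\end{proof}

\subsection{The Charging Scheme} \label{ssc:single}

Consider one execution of Algorithm~\ref{alg:sampled} with a fixed input $(g, x)$, and let $(A, v)$ be its output.

\begin{lemma} \label{lem:abort}
The execution aborts with probability at most $\eps$.
\end{lemma}
\begin{proof}
An abort implies that $Z_i \triangleq \sum_{e, j} X_{e,j} \cdot c_i(\{e\})$ exceeds $b_i$ for some $i \in [d]$. This is impossible when $b_i = 0$, because then all elements of $E_G$ have cost zero in knapsack $i$. Otherwise, $Z_i$ has mean at most $(1 - \eps) b_i$ and variance at most $\delta b_i \cdot \bE[Z_i] \leq \delta b_i^2$. Chebyshev's inequality gives $\Pr[Z_i > b_i] \leq \delta / \eps^2 = \eps / d$, and the lemma follows by the union bound.
\end{proof}

For $a \in A$, let $g_a > 0$ be the marginal of $a$ when it was added, and let $\psi(a)$ be the value of $\psi_{j_a}$ at that time. Then,
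\begin{equation} \label{eq:g_of_A}
	g(A) = f(G) + \sum_{a \in A} g_a \geq W \enspace.
\end{equation}
We split $k g_a$ into two parts. The part $k \psi(a) g_a$ pays for the elements of $O$ that are blocked by the $k$-system. The rest pays for the elements of $O$ that were tested without success, and we denote its total by
\[
	U \triangleq k \sum_{a \in A} (1 - \psi(a)) g_a \leq k \cdot (g(A) - f(G)) \enspace.
\]
The next two lemmata deal with these two parts.

\begin{lemma} \label{lem:blocked}
It always holds that
\[
	\psi_1 \cdot g(O \mid A) \leq k \cdot g(A) - U + v(O) + \psi_1 \cdot \OPT \cdot \one[\text{the execution aborts}] \enspace.
\]
\end{lemma}
\begin{proof}
Suppose first that the execution aborts. Since $O \setminus A$ is feasible, $g(O \mid A) \leq f(O \setminus A \mid G \cup A) \leq f(O \setminus A) \leq \OPT$. The lemma follows in this case because $k \cdot g(A) - U$ and $v(O)$ are non-negative.

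Suppose now that it does not abort. List the elements of $G$, followed by the elements of $A$ in their order of addition. Assign the value $W$ to each element of $G$, and the value $\psi(a) g_a$ to each $a \in A$. These values are non-increasing. Indeed, all priorities are at most $W$, the priority of an element that obeys the condition of Line~\ref{line:candidate} never increases, and an element that violates this condition never obeys it again. Thus, Lemma~\ref{lem:charging} applies to this list and to $O$, and by~\eqref{eq:g_of_A} it gives
\begin{equation} \label{eq:theta_sum}
	\sum_{o \in O} \theta(o) \leq k \Big(qW + \sum_{a \in A} \psi(a) g_a\Big) = k \cdot g(A) - U \enspace.
\end{equation}

We claim that every $o \in O \setminus A$ obeys
\begin{equation} \label{eq:per_element}
	\psi_1 \cdot g(o \mid A) \leq \theta(o) + v_o \enspace.
\end{equation}
This is trivial if $g(o \mid A) \leq 0$, so assume otherwise, and let $j$ be the final value of $j_o$. The element $o$ was tested $j - 1$ times, and by submodularity its marginal was at least $g(o \mid A)$ in each test. By Observation~\ref{obs:psi},
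\[
	v_o \geq \frac{k}{M} \sum_{i = 1}^{j - 1} (1 - \psi_i) \cdot g(o \mid A) = (\psi_1 - \psi_j) \cdot g(o \mid A) \enspace.
\]
If $j = M + 1$, this proves~\eqref{eq:per_element}. If $j \leq M$, then the loop could only have ended with $(G \cup A) + o \notin \cI$. Since $G + o \in \cI$, the element in position $i(o)$ of our list belongs to $A$. At the test in which that element was added, $o$ obeyed the condition of Line~\ref{line:candidate} and had priority at least $\psi_j \cdot g(o \mid A)$. Hence $\theta(o) \geq \psi_j \cdot g(o \mid A)$, which proves~\eqref{eq:per_element} in this case too.

The lemma now follows by summing~\eqref{eq:per_element} over $o \in O \setminus A$, and using submodularity and~\eqref{eq:theta_sum}.
\end{proof}

\begin{lemma} \label{lem:reports}
It holds that $\bE[x \cdot v] \leq \bE[U] + 3 \eps k \cdot \bE[g(A)]$.
\end{lemma}
\begin{proof}
Let $Y_{e,j}$ be the amount that Line~\ref{line:report} adds to $v_e$ in the $j$-th test of $e$, or $0$ if there is no such test. The algorithm does not look at $X_{e,j}$ before this test, so $Y_{e,j}$ is a function of the other coins and is independent of $X_{e,j}$. Therefore,
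\[
	(1 - \eps) \cdot \bE[x \cdot v] = \bE\Big[\sum_{e,j} M X_{e,j} Y_{e,j}\Big] \enspace.
\]
The tests that add an element to $A$ contribute exactly $U$ to the last sum. The only other test that can contribute is one that causes an abort, and it contributes at most $kW$. By Lemma~\ref{lem:abort}, $(1 - \eps) \cdot \bE[x \cdot v] \leq R$, where $R \triangleq \bE[U] + \eps k W$. Since $U \leq k(g(A) - f(G))$ and $\eps W \leq f(G)$, we have $R \leq k \cdot \bE[g(A)]$. Thus,
\[
	\bE[x \cdot v] \leq R + 2 \eps R \leq \bE[U] + \eps k W + 2 \eps k \cdot \bE[g(A)] \enspace,
\]
and the lemma follows because $W \leq g(A)$ by~\eqref{eq:g_of_A}.
\end{proof}

Taking the expectation in Lemma~\ref{lem:blocked}, and applying Lemmata~\ref{lem:abort} and~\ref{lem:reports}, we obtain the following.

\begin{proposition} \label{prop:single}
For every input $(g, x)$, the output of Algorithm~\ref{alg:sampled} obeys
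\[
	\psi_1 \cdot \bE[g(O \mid A)] \leq (1 + 3\eps) k \cdot \bE[g(A)] + \bE[v(O) - x \cdot v] + \eps \psi_1 \cdot \OPT \enspace.
\]
\end{proposition}

\subsection{Learning the Sampling Rates} \label{ssc:learning}

The term $v(O) - x \cdot v$ is the regret for having used $x$ rather than the indicator vector of $O$. The next lemma is the standard regret bound for the follow-the-regularized-leader rule (see~\cite{shalev2012}). We include its proof to make clear that it holds even though $v^t$ depends on $x^t$.

\begin{lemma} \label{lem:regret}
It always holds that $\sum_{t=1}^T [v^t(O) - x^t \cdot v^t] \leq \eps k W T$.
\end{lemma}
\begin{proof}
Let $F_t(x) \triangleq \sum_{s \leq t} v^s \cdot x - \|x\|_2^2 / (2\lambda)$, and define $x^{T+1}$ by the same rule as the other vectors. Then $x^{t+1}$ maximizes $F_t$ over $P$, and so
\[
	F_t(x^{t+1}) = F_{t-1}(x^{t+1}) + v^t \cdot x^{t+1} \leq F_{t-1}(x^t) + v^t \cdot x^{t+1} \enspace.
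\]
We sum this inequality over $t$. Since $F_0(x^1) \leq 0$ and the indicator vector of $O$ is in $P$, we get
\[
	\sum_{t=1}^T v^t(O) - \frac{n}{2\lambda} \leq F_T(x^{T+1}) \leq \sum_{t=1}^T v^t \cdot x^{t+1} \enspace.
\]
Projection onto a convex set does not increase distances, and the entries of $v^t$ lie in $[0, kW]$. Hence, $v^t \cdot (x^{t+1} - x^t) \leq \lambda \|v^t\|_2^2 \leq \lambda n k^2 W^2$. Altogether, since $T \geq 2n^2/\eps^2$,
\[
	\sum_{t=1}^T [v^t(O) - x^t \cdot v^t] \leq \frac{n}{2\lambda} + \lambda n k^2 W^2 T = \frac{n^2 k W}{\eps} + \frac{\eps k W T}{2} \leq \eps k W T \enspace. \qedhere
\]
\end{proof}

We can now prove our last theorem.

\thmKnapsack*
\begin{proof}
The running time was bounded in Section~\ref{sec:knapsack}. Both $g^t$ and $x^t$ are determined by the iterations before $t$, so Proposition~\ref{prop:single} applies to iteration $t$ conditioned on these iterations. We take expectations, sum over $t$, and apply Lemma~\ref{lem:regret}. Since $W \leq g^t(A^t)$ by~\eqref{eq:g_of_A}, this gives
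\[
	\psi_1 \sum_{t=1}^T \bE[g^t(O \mid A^t)] \leq (1 + 4\eps) k \sum_{t=1}^T \bE[g^t(A^t)] + \eps \psi_1 T \cdot \OPT \enspace.
\]
By the definition of $\kappa$, the quantities $\Delta^t = g^t(O \mid A^t) - \kappa \cdot g^t(A^t)$ therefore obey
\begin{equation} \label{eq:delta}
	\frac{1}{T} \sum_{t=1}^T \bE[\Delta^t] \leq \eps \cdot \OPT \enspace.
\end{equation}
Let $A^*$ be the output of Algorithm~\ref{alg:knapsack}, and note that $f(A^*) \geq h(A^t)$ for every $t$.

In the monotone case all prices are zero, so~\eqref{eq:identity} becomes $(\kappa + 1) h(A^t) = h(O \cup A^t) - \Delta^t \geq h(O) - \Delta^t$. Together with Lemma~\ref{lem:guess} and~\eqref{eq:delta}, this yields
\[
	(\kappa + 1) \cdot \bE[f(A^*)] \geq (1 - 2\eps) \cdot \OPT \enspace.
\]
In the non-monotone case, Proposition~\ref{prop:prices}, Lemma~\ref{lem:guess}, Inequality~\eqref{eq:delta} and the bound $W \leq \OPT$ yield
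\[
	(\kappa + 1) \cdot \bE[f(A^*)] \geq \Big(\frac{\kappa}{\kappa + 1} - 4\eps\Big) \OPT \geq (1 - 8\eps) \cdot \frac{\kappa}{\kappa + 1} \cdot \OPT \enspace.
\]
By Observation~\ref{obs:psi}, $1 \leq \kappa \leq (1 + O(\eps)) k^*$. The two approximation ratios are thus at most $(1 + O(\eps))(k^* + 1)$ and $(1 + O(\eps))(k^* + 2 + 1/k^*)$, where the hidden constants are absolute. Rescaling $\eps$ completes the proof.
\end{proof}

\end{document}
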